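\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\comi}[1]{\langle#1\rangle}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bb}{\mathbf b}
\newcommand{\bR}{\mathbf R}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Prandtl layers are limits of Navier--Stokes flows]{Prandtl layers in Gevrey function space are limits of unforced Navier--Stokes flows without structural assumption}
\author{Claude}
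\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Gevrey solutions of the two dimensional Prandtl equation with constant outer flow are boundary layers of exact solutions of the unforced Navier--Stokes equations. No monotonicity, concavity or spectral stability is assumed. For Gevrey index less than $2$ the result holds as long as the Prandtl solution exists, and for index $2$ it holds for a short time. The Navier--Stokes data are prepared: they contain a thin Couette strip of vanishing energy, which stores exponentially small waves that later cancel every Rayleigh instability of the layer.
\end{abstract}

\maketitle

\section{Introduction and main results}

Prandtl's theory raises two mathematical questions. One is whether the boundary layer equation can be solved. The other is whether its solutions describe viscous flows. This paper is about the second question.

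Let $\mathbb H=\mathbb T\times\mathbb R_+$ with $\mathbb T=\mathbb R/2\pi\mathbb Z$, and fix $U\in\mathbb R$. We consider the Navier--Stokes system
\begin{equation}\label{ns}
\left\{\begin{aligned}
&\partial_t\bu+\bu\cdot\nabla\bu+\nabla p-\nu\Delta\bu=0,\quad \operatorname{div}\bu=0,\quad (x,y)\in\mathbb H,\\
&\bu|_{y=0}=0,\quad \bu-(U,0)\in L^2(\mathbb H).
\end{aligned}\right.
\end{equation}
Prandtl's ansatz is $\bu\approx(u(t,x,y/\sqrt\nu),0)$ near the wall, where
\begin{equation}\label{pr}
\left\{\begin{aligned}
&\partial_tu+u\partial_xu+v\partial_zu-\partial_z^2u=0,\quad v=-\int_0^z\partial_xu\,d\tilde z,\\
&u|_{z=0}=0,\quad\lim_{z\to+\infty}u=U.
\end{aligned}\right.
\end{equation}

The solvability of \eqref{pr} is well understood. Monotone data were treated by Oleinik \cite{OS}. Without monotonicity there are instabilities of Gevrey-$2$ strength \cite{GD}. Well-posedness in Gevrey class $2$ without structural assumption is due to Dietert and G\'erard-Varet \cite{DG} in two dimensions and to Li, Masmoudi and Yang \cite{LMY} in three. Solutions can blow up in finite time \cite{EE,CGIM}.

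Much less is known about the ansatz. Sammartino and Caflisch \cite{SC} justified it for analytic data. The inviscid limit also holds when the vorticity vanishes near the wall \cite{Mae} or the data are analytic near it \cite{KVW}. These are short time results. Beyond analyticity, the ansatz is known for Gevrey perturbations of concave layers \cite{GMM,GMM2,CWZ}. Concavity excludes Rayleigh instabilities, which grow like $e^{ct/\sqrt\nu}$ and make the ansatz unstable \cite{Gr,GN}. This growth overwhelms Gevrey regularity at once, and it can overwhelm analytic regularity after a finite time.

Instability shows that some Navier--Stokes solutions leave the ansatz. It does not tell us whether any solution follows it. Thus it was not known whether the general solutions of \cite{DG,LMY}, or analytic solutions on their whole lifespan, are related to \eqref{ns} at all. We show that in two dimensions they are.

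\medskip
\noindent\textbf{Notations.} We put $\delta=\sqrt\nu$, $z=y/\delta$, $\comi z=(1+z^2)^{1/2}$, $D=-i\partial_x$, $\nabla^\perp=(\partial_y,-\partial_x)$ and $\curl\bw=\partial_yw_1-\partial_xw_2$. The Dirichlet inverse of the Laplacian is $\Delta_D^{-1}$. The Fourier coefficients of $f$ in $x$ are $f_k$, and $\norm f$ is the $L^2$ norm in all variables of $f$, time included, unless stated otherwise. We write
\[
[f]_r=\sum_ke^{r|k|}\sup|f_k|.
\]
If a multiplier $m>0$ satisfies $m(k)\le Ce^{r|k-l|}m(l)$, then $m(D)fm(D)^{-1}$ has norm at most $C[f]_r$ on $L^2$. A quantity is \emph{negligible} if it is $O(e^{-M/\delta})$ for every $M$. We use the standard estimate
\begin{equation}\label{stokes}
\norm{\partial_t\bv}+\nu\norm{\nabla^2\bv}+\norm{\nabla q}\le C\norm f
\end{equation}
for the Stokes system $\partial_t\bv-\nu\Delta\bv+\nabla q=f$ in $\mathbb H$ with zero initial and boundary data. Here $C$ is an absolute constant.

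\begin{definition}
For $\rho>0$ and $\sigma\ge1$, the set $X_{\rho,\sigma}$ consists of the functions $u(x,z)$ with $u|_{z=0}=0$, $u\to U$ as $z\to+\infty$, and
\[
\norm u_{\rho,\sigma}=\sum_ke^{\rho|k|^{1/\sigma}}\sum_{j=1}^3\norm{\comi z^6\partial_z^ju_k}_{L^2(\mathbb R_+)}<+\infty.
\]
A solution of \eqref{pr} is \emph{regular} on a compact time interval if there is $\rho>0$ such that $[e^{Mz}\partial_t^i\partial_z^j(u-U)]_\rho<+\infty$ for all $i,j,M$.
\end{definition}

The main result is the following.

\begin{theorem}\label{main}
Let $1\le\sigma\le2$, and let $u\in L^\infty([0,T];X_{\rho,\sigma})$ solve \eqref{pr}. If $\sigma<2$, then $T$ is arbitrary. If $\sigma=2$, assume $T\le T_*$, where $T_*>0$ depends only on $\rho$ and on the bound for $\norm u_{\rho,2}$.

Then there are $B\in C_c^\infty((1,5))$, numbers $h_\nu$ with $\sqrt\nu\ll h_\nu\ll1$, and smooth solutions $\bu^\nu$ of \eqref{ns} such that, for every $T'<T$,
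\begin{gather*}
\lim_{\nu\to0}\ \sup_{[0,T']\times\mathbb H}\Big|\bu^\nu(t,x,y)-\Big(u\Big(t,x,\frac y{\sqrt\nu}\Big)+B\Big(\frac y{h_\nu}\Big),0\Big)\Big|=0,\\
\lim_{\nu\to0}\ \sup_{[0,T']}\norm{\bu^\nu(t)-(U,0)}_{L^2(\mathbb H)}=0.
\end{gather*}
\end{theorem}

The shear $B$ is invisible on both scales. The Euler limit is the uniform flow, and $u_1^\nu(t,x,\sqrt\nu z)\to u(t,x,z)$ uniformly for $z\le h_\nu/\sqrt\nu$. Theorem \ref{main} is deduced from a quantitative statement.

\begin{theorem}\label{reg}
Let $u$ be a regular solution of \eqref{pr} on a neighbourhood of $[0,T]$, with $|u|\le M_0$. There is $B\in C_c^\infty((1,5))$, depending only on $U$, $M_0$ and an upper bound for $T$, with the following property. For every sufficiently small $d>0$ and all $\nu\le\nu_0(d)$, the system \eqref{ns} has a smooth solution with
\[
\sup_{[0,T]}\big\Vert\bu^\nu-\big(u(t,x,y/\sqrt\nu)+B(y/d),0\big)\big\Vert_{L^\infty\cap L^2}\le C_d\sqrt\nu.
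\]
\end{theorem}

\begin{remark}
The profiles $u(t,x,\cdot)$ may have reversed flow, inflection points and Rayleigh eigenvalues that appear and disappear in time. If an analytic solution blows up at time $T^*$, the theorems apply on every interval $[0,T]$ with $T<T^*$.
\end{remark}

\begin{remark}
These are existence statements. The initial data depend on $\nu$ and are tuned with exponential precision, and in view of \cite{Gr,GN} no stability can be expected. The inviscid limit for arbitrary data \cite{Ka} is not settled here. We also do not treat three dimensions or nonconstant outer flows. Section \ref{secwave} uses the fact that a plane flow with constant vorticity transports vorticity perturbations as a passive scalar.
\end{remark}

Section \ref{secobs} explains the method and states an observability estimate, which is the core of the paper. It is proved in Sections \ref{secapp}--\ref{secadj}. The last section proves the two theorems.

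\section{Observability estimate}\label{secobs}

\subsection{Methodologies for a toy model}
It is natural to try to cancel the unstable modes by a choice of initial data. The difficulty is seen in a mode of frequency $k\sim1/\delta$ which is first damped and then unstable:
\[
\delta a'(t)=(t-t_*)a(t)+f(t)+b(t),\qquad 0<t_*<T.
\]
Here $f$ is the error of an approximate solution. The function $a$ stays small only if $\int e^{-(t-t_*)^2/2\delta}(f+b)\,dt$ nearly vanishes. The value $a(0)$ is of little use, because it has been damped by the time $t_*$. We need an input $b$ that acts at the right time and with the right phase speed.

Such an input can be stored above the layer. In a shear flow $U_d(y)$ with constant slope, a weak vorticity wave $\varpi$ is transported. Near the wall it induces a potential flow whose amplitude is proportional to
\[
b(t)=\int e^{-|k|y}e^{-ikU_d(y)t}\varpi_k(0,y)\,dy.
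\]
If $U_d$ takes all values in a large interval, we can produce pulses with any relevant phase speed at any prescribed time. This is the mechanism of Orr \cite{Orr}. When the shear lies at distance $O(d)$ from the wall, we shall see that the cost is $e^{C\eps/\delta}$, where $\eps$ can be taken small with $d$. On the other hand, analyticity gives $f=O(e^{-c_1/\delta})$ with $c_1$ independent of $d$. So the cost can be paid.

Several ideas are borrowed from control theory. We gain controllability by inserting an auxiliary flow, as in Coron's return method \cite{Cor}. We argue by duality \cite{Lio}, and Lemma \ref{ray} is a version of the Hautus test \cite{Hau}. In our problem, however, nothing acts on the fluid after the initial time.

\subsection{Auxiliary flow and statement of the estimate}
Until the end of the proof of Theorem \ref{reg}, $u$ is regular on $I=[-4s,T+4s]$ with radius $\rho\le1$, where $0<s\le1/4$, and $|u|\le M_0$. Put $R=M_0+T+7$; any larger value would also do. Choose $B\in C_c^\infty((1,5))$ with $U+B(\eta)=2R(\eta-3)$ for $\eta\in[2,4]$, and set
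\[
U_d(y)=U+B(y/d),\qquad J=(9d/4,15d/4).
\]
Constants denoted by $C$ depend only on $u$, $T$, $M_0$. The notation $\lesssim$ allows dependence on $d$ and on the parameter $\eps$ below, but never on $\delta$. We always take $\delta$ small after the other parameters are fixed.

Let $m=\int_0^\infty(u-U)\,dz$, and define the outer corrector by
\[
\partial_t\omega^1+U_d\partial_x\omega^1=U_d''\partial_x\psi^1,\qquad\psi^1=e^{-|D|y}m+\Delta_D^{-1}\omega^1,\qquad\omega^1|_{t=-4s}=0.
\]
Fix a smooth cutoff $\chi$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[3/4,\infty)$. Put
\begin{gather*}
\bu^\ell=-\nabla^\perp\Big(\chi(y/d)\Big(\delta\int_z^\infty(u-U)\,d\tilde z+\delta^2\partial_y\psi^1(t,x,0)\,ze^{-z^2}\Big)\Big),\\
\bu_0=(U_d,0)+\delta\nabla^\perp\psi^1+\bu^\ell.
\end{gather*}
The field $\bu_0$ is divergence free and vanishes on the wall.

\begin{proposition}\label{app}
There are $r,c_1\in(0,1)$, independent of $d$, with the following property. For small $\delta$ there is a divergence free $\bv$, vanishing on the wall, such that $\tilde\bu=\bu_0+\bv$ satisfies on $[-3s,T+3s]$:
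\begin{enumerate}
\item[(a)] $\tilde\bu$ solves \eqref{ns} with a force $\bR$ such that $\norm{e^{r|D|}\bR}\le e^{-c_1/\delta}$;
\item[(b)] $\sum_ke^{2r|k|}\sup_t\big(\norm{\bv_k}_{L^2_y}+\delta\norm{(\nabla\bv)_k}_{L^2_y}+\delta^2\norm{(\nabla^2\bv)_k}_{L^2_y}\big)\lesssim\delta^{3/2}$;
\item[(c)] for $y\in J$, both $\nabla\curl\tilde\bu$ and $\tilde\bu-(U_d,0)-\delta\bb$ are negligible in $[\,\cdot\,]_r$. Here $\bb$ is holomorphic in $(x,y)$, with $|\bb|\lesssim1$, for $|\im x|<r$ and $\re y\in J$.
\end{enumerate}
\end{proposition}

Write $\bu^\sharp=\tilde\bu-\bu^\ell$, and let $\tilde\omega,\omega^\ell,\omega^\sharp$ be the curls of $\tilde\bu,\bu^\ell,\bu^\sharp$. By (b),
\begin{equation}\label{sharp}
\begin{gathered}
{}[\bu^\sharp-(U_d,0)]_r\lesssim\delta,\qquad[\nabla\bu^\sharp]_r\lesssim1,\\
\sum_ke^{r|k|}\sup_t\big(\norm{(\omega^\sharp-U_d')_k}_{L^2_y}+\delta\norm{(\nabla\omega^\sharp)_k}_{L^2_y}\big)\lesssim\delta^{1/2}.
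\end{gathered}
\end{equation}
Moreover $\bu^\ell=(u-U,0)+O(\delta)$ and $\omega^\ell=\delta^{-1}\partial_zu+O(1)$. These expansions hold in $[e^{Mz}\,\cdot\,]_r$ for every $M$, and can be differentiated in $x$ and $z$.

The linearized operator and its adjoint are
\[
L\bw=\partial_t\bw+\tilde\bu\cdot\nabla\bw+\bw\cdot\nabla\tilde\bu-\nu\Delta\bw,\qquad
L^*\varphi=-\partial_t\varphi-\tilde\bu\cdot\nabla\varphi+(\nabla\tilde\bu)^T\varphi-\nu\Delta\varphi.
\]
We work on $I_1=[-s,T+s]$. For $\eps>0$ and $A\ge1$ put
\begin{equation}\label{weight}
\begin{gathered}
\gamma=\eps/\delta,\qquad\varrho(t)=\eps^5e^{-A(t+s)},\qquad\mu_1(k)=(|k|-2\eps^{-3}/\delta)_+,\\
\Lambda=e^{-\gamma t+\varrho(t)\mu_1(D)}.
\end{gathered}
\end{equation}
A \emph{test field} is a smooth divergence free field with finitely many Fourier modes, which vanishes on the wall, for large $y$, and near both ends of $I_1$. Let $\mathbb P$ be the Leray projector.

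\begin{theorem}[Observability estimate]\label{obs}
There are $A$ and $\eps_0>0$ such that, for $\eps\le\eps_0$, $d\le\eps^5$ and small $\delta$, every test field satisfies
\[
\norm{\Lambda^{-1}\varphi}\le e^{(T+4)\gamma}\norm{\Lambda^{-1}\mathbb PL^*\varphi}.
\]
\end{theorem}

The point is that $\eps$ can be much smaller than the growth rate of the Rayleigh modes.

\section{Estimate on the approximate solution}\label{secapp}

In this section we prove Proposition \ref{app}. We solve the equations exactly for the frequencies $|k|\le\theta/\delta$, with $\theta$ small but independent of $d$.

\medskip
\noindent\emph{Step 1) The residual of $\bu_0$.} In the equation for $\omega^1_k$ the transport is skew, and $U_d''\partial_x\Delta_D^{-1}$ is bounded uniformly in $k$. Hence $\nabla\psi^1$ is smooth and analytic in $x$ with any radius less than $\rho$. Also $\omega^1$ is supported where $U_d''\ne0$, and $\nabla^\perp\psi^1$ solves the Euler equations linearized at $(U_d,0)$.

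Insert $\bu_0$ in \eqref{ns}, with $\delta$ times the corresponding pressure. For $y\le d/2$ its normal component is $\delta v+O(\delta y+\delta^2)$. So the terms of order one cancel by \eqref{pr}. The residual $\bR_0$ is the sum of an outer term of size $\delta^2$ and a term of size $\delta$ which decays rapidly in $z$. Thus
\[
\norm{e^{\rho|D|/2}\bR_0}+\norm{e^{\rho|D|/2}\partial_t\bR_0}\lesssim\delta^{3/2}.
\]
For $2d<y<4d$ the vorticity of $\bu_0$ is constant, so $\curl\bR_0=0$ there.

\medskip
\noindent\emph{Step 2) A linear estimate.} Let $P$ be the projection on $|k|\le\theta/\delta$. Consider the solution $\bv=P\bv$ of
\[
\partial_t\bv+P(\bu_0\cdot\nabla\bv+\bv\cdot\nabla\bu_0)+\nabla q-\nu\Delta\bv=Pf,\qquad\operatorname{div}\bv=0,
\]
with zero data on the wall and at $t=-4s$. Put $N=(\lambda^2+D^2)^{1/2}$, $\varrho_0(t)=\frac\rho4e^{-A_0(t+4s)}$, and $(V,Q,F)=Ne^{\varrho_0N}(\bv,q,f)$. We claim that, for suitable $A_0$ and $\theta$ independent of $d$, and $\lambda$ large,
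\begin{equation}\label{lin}
\norm\bv_*:=\norm{\partial_tV}+\norm{NV}+\nu\norm{\nabla^2V}\lesssim\norm F.
\end{equation}

Let $W=e^{-K\min(z,K)}$ with $K\ge1$, and pair the equation for $V$ with $W^2NV$. This gives
\begin{multline*}
A_0\norm{\varrho_0^{1/2}WNV}^2+\nu\norm{WN^{1/2}\nabla V}^2\\
\le E_1+E_2+E_3+C_{K,d}\big(\norm V+\delta\norm{\nabla V}+\norm F\big)\norm{NV}.
\end{multline*}
The terms $E_1,E_2,E_3$ come from $(u+B(y/d))\partial_x\bv$, from $\delta^{-1}v_2\partial_zu$, and from the pressure.

The multiplier $n_k=N_k^{3/2}e^{\varrho_0N_k}$ satisfies
\[
|n_k-n_l|\le C(\varrho_0+N_l^{-1})\comi{k-l}^3e^{\varrho_0|k-l|}n_l.
\]
Since $B$ is independent of $x$, the transport gives $E_1\le C\norm{(\varrho_0+\lambda^{-1})^{1/2}WNV}^2$.

Next, $\delta^{-1}V_2=-\partial_x\int_0^zV_1\,d\tilde z$. For any function $g(z)$,
\[
\Big\Vert W\int_0^zg\Big\Vert_{L^2(0,K)}\le K^{-1}\norm{Wg}_{L^2_z},\qquad W(z)\Big|\int_0^zg\Big|\le z^{1/2}\norm{Wg}_{L^2_z}.
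\]
The first bound is Young's inequality, and the second holds because $W$ is nonincreasing. As $\partial_zu$ decays rapidly, $E_2\le CK^{-1}\norm{WNV}^2$.

The pressure term is the integral of $Q\,\partial_y(W^2)NV_2$ over $y\le K\delta$. We have
\[
|V_{2,k}|\le|k|y^{1/2}\norm{V_k}_{L^2_y},\qquad\sup_y|Q_k|\le C|k|^{-1/2}\norm{(\nabla Q)_k}_{L^2_y}.
\]
Hence $E_3\le C_K\theta^{1/2}\norm{\nabla Q}\norm{NV}$. Finally, \eqref{stokes} and Hardy's inequality give
\[
\norm\bv_*+\norm{\nabla Q}\le C(1+A_0)\norm{NV}+C_d\big(\norm V+\delta\norm{\nabla V}+\norm F\big).
\]
Now choose $A_0$ large, then $K$ large, then $\theta$ small. None of these choices involves $d$. The terms $\norm V$ and $\delta\norm{\nabla V}$ are absorbed by taking $\lambda$ large, depending on $d$. This proves \eqref{lin}.

\medskip
\noindent\emph{Step 3) The nonlinear problem.} Mode by mode, $\norm\cdot_*$ controls $V$ and $\delta\partial_yV$ in $L^\infty_tL^2_y$, and $V_2$ in $L^2_tL^\infty_y$. Therefore
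\[
\norm{Ne^{\varrho_0N}(\bv\cdot\nabla\bv')}\lesssim\delta^{-1}\norm\bv_*\norm{\bv'}_*.
\]
Let $\eta(t)$ be smooth, vanishing near $-4s$ and equal to $1$ for $t\ge-3s$. The contraction principle solves the problem of Step 2 with $f=-\eta\bR_0-\bv\cdot\nabla\bv$, and $\norm\bv_*\lesssim\delta^{3/2}$. Differentiating in time and using \eqref{lin} again gives $\norm{\partial_t\bv}_*\lesssim\delta^{3/2}$. So (b) holds with $2r=\varrho_0(T+4s)$. For $t\ge-3s$ the remaining force is
\[
\bR=(1-P)(\bR_0+\bu_0\cdot\nabla\bv+\bv\cdot\nabla\bu_0+\bv\cdot\nabla\bv).
\]
Hence $\norm{e^{r|D|}\bR}\lesssim e^{-r\theta/\delta}$, and (a) holds with $c_1=r\theta/2$.

\medskip
\noindent\emph{Step 4) The Couette strip.} For $2d<y<4d$, the function $\omega=\curl\bv=P\omega$ solves
\[
\partial_t\omega+P(\tilde\bu\cdot\nabla\omega)=\nu\Delta\omega,\qquad\omega|_{t=-4s}=0,
\]
and $\tilde\bu=(U_d,0)+O(\delta)$. Let $\zeta=\zeta_0(y)e^{M\phi(y)/\delta}$. Here $\zeta_0\in C_c^\infty((2d,4d))$, and $\phi\ge0$ is Lipschitz, vanishes where $\zeta_0\ne1$, and equals $1$ near $\bar J$. The energy inequality reads
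\[
\frac d{dt}\norm{\zeta\omega}^2_{L^2(\mathbb H)}\le C_{M,d}\big(\norm{\zeta\omega}^2_{L^2(\mathbb H)}+1\big).
\]
So $\omega$ is negligible near $\bar J$. Interior parabolic estimates lose only powers of $\delta$, and the weight $e^{2r|k|}$ loses at most $e^{2r\theta/\delta}$. Thus the derivatives of $\omega$ are negligible in the analytic norm as well.

Up to a negligible term, the stream function of $\tilde\bu-(U_d,0)$ is therefore harmonic near $\bar J$. Its nonzero modes are combinations of $e^{\pm|k|y}$, whose moduli do not depend on $\im y$, and its zero mode gives a constant velocity. Together with (b), this proves (c).\qed

\section{Estimate on the waves in the Couette strip}\label{secwave}

From now on $\eps$ is small and $d\le\eps^5$. For $\bw=\nabla^\perp\psi$ and $\varpi=\Delta\psi$ we have
\[
\curl L\bw=\partial_t\varpi+\tilde\bu\cdot\nabla\varpi+\bw\cdot\nabla\tilde\omega-\nu\Delta\varpi.
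\]
We construct fields which solve this equation outside the boundary layer and have a prescribed potential part inside it. Let $\tau$ be the dual variable of $t$, and put
\begin{gather*}
\beta=\frac r{100(T+9)},\qquad\mathcal B=\Big\{(\tau,k):\ \frac\eps{2\beta}\le\delta|k|\le\eps^{-3},\ |\tau|\le(M_0+1)|k|\Big\},\\
\mu(k)=\min(|k|,2\eps^{-3}/\delta),\qquad\Theta=\Lambda e^{-\mu(D)\min(y,5d)},\qquad\norm f_\flat^2=\sum_k\int_{I_1}\sup_y|f_k|^2\,dt.
\end{gather*}

\begin{proposition}\label{wave}
Let $a\in L^2(\mathbb R\times\mathbb T)$ have norm $1$ and spectrum in $\mathcal B$. There is a field $\bw=\nabla^\perp\psi$ on $I_1\times\mathbb H$, with $\psi|_{y=0}=0$, such that:
\begin{enumerate}
\item[(i)] $\norm{\Lambda\bw}\le e^{(T+3)\gamma}$;
\item[(ii)] for $y\le d$ we have $\bw=\bw^0+\bw'$, where
\[
\bw^0=\nabla^\perp\big(\delta^{1/2}e^{\gamma t}\sinh(|D|y)a\big),\qquad\norm{1_{y\le d}\Theta\bw'}_\flat\lesssim1;
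\]
\item[(iii)] $\curl L\bw=\bw\cdot\nabla\omega^\ell+\bu^\ell\cdot\nabla\varpi_2+\partial_yf_1+f_2$, where $f_2$ is supported in $y\in\bar J$ and
\[
\norm{\Theta\varpi_2}+\norm{\Lambda f_1}+\norm{\Lambda f_2}\lesssim1.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
On $J$ we use the variable $c=U_d(y)=S(y-3d)$, where $S=2R/d$. It ranges over $|c|<3R/2$. In this proof a term is \emph{harmless} if it is $O(e^{-c'/\delta})$ for some $c'>0$ after multiplication by $\Lambda$.

\medskip
\noindent\emph{Step 1) Wave packets.} Let $k$ be a frequency of $\mathcal B$, let $t_0\in[-2s,T+2s]$ and $|c_0|\le M_0+2$. Put $c_*=c_0+i\gamma/k$, so that $|\im c_*|\le2\beta$, and
\[
\Phi=ikx-ikc(t-t_0)+|k|y+\gamma t_0-\gamma(c-c_*)^2.
\]
Then $(\partial_t+c\partial_x)\Phi=0$. For real $x,y$ and $t\in I_1$,
\begin{equation}\label{size}
|e^{\Phi-\gamma t}|\le e^{(T+2)\gamma-\gamma(c-c_0)^2}.
\end{equation}
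The function $He^\Phi$ solves $(\partial_t+c\partial_x+\delta\bb\cdot\nabla-\nu\Delta)(He^\Phi)=0$ if
\[
(\partial_t+c\partial_x)H=\mathcal DH:=\delta^2\Delta H+\delta(2\delta\nabla\Phi-\bb)\cdot\nabla H+\big(\delta^2\nabla\Phi\cdot\nabla\Phi+\delta^2\Delta\Phi-\delta\bb\cdot\nabla\Phi\big)H.
\]
Use the variable $x'=x-c(t-t_0)$, in which the left side is $\partial_tH$. Consider the domain
\[
|\im x'|<r/2,\qquad|\re c|<5R/4,\qquad|\im c|<4\beta,
\]
and allow $c_0$ to move by a complex amount less than $\beta/2$. Since $4\beta(T+1)\le r/25$, Proposition \ref{app}(c) shows that $\mathcal D$ is a second order operator in $\delta\nabla$ with holomorphic coefficients of size $\lesssim1$.

Set $H^{(0)}=1$ and $H^{(j+1)}=\int_{t_0}^t\mathcal DH^{(j)}dt$. Apply Cauchy's estimates $j$ times, each time shrinking the domain by an amount proportional to $1/j$. On a fixed slightly smaller domain,
\[
|H^{(j)}|\le\frac{\big(C_{\eps,d}(1+\delta j)^2|t-t_0|\big)^j}{j!}.
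\]
So $H=\sum_{j\le1/\delta}H^{(j)}$ solves the equation up to a negligible error. Its Fourier coefficients in $x$ satisfy
\begin{equation}\label{amp}
|(H-1)_n|\lesssim|t-t_0|e^{-r|n|/4}.
\end{equation}
We discard the modes $|n|>|k|/2$ of $H$. Since $r|k|\ge50(T+9)\gamma$, \eqref{size} shows that the resulting error in the equation for $He^\Phi$ is harmless. Now $He^\Phi$ has only frequencies between $|k|/2$ and $3|k|/2$ in modulus. On these, $\Lambda=e^{-\gamma t}$ and $\mu(D)=|D|$.

\medskip
\noindent\emph{Step 2) Superposition.} Let $g_k(t)=e^{-k^2t^2/4\gamma}$ and
\[
G_k(t_0,c_0)=\frac{|k|}{2\pi\norm{g_k}^2}\int a_k(t)e^{ikc_0(t-t_0)}g_k(t-t_0)\,dt.
\]
By Fourier inversion and Plancherel's theorem,
\begin{equation}\label{stft}
a_k(t)=\iint G_ke^{-ikc_0(t-t_0)}g_k(t-t_0)\,dt_0\,dc_0,\qquad\norm{G_k}\lesssim\delta^{-3/4}\norm{a_k}.
\end{equation}
We restrict $(t_0,c_0)$ to the range of Step 1. This changes the integral on $I_1$ by an exponentially small amount, because $g_k$ and its Fourier transform are Gaussians and $a$ has spectrum in $\mathcal B$.

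Suppose $E(t,t_0,c_0)$ is holomorphic in $c_0$ on a fixed neighbourhood of this range, and $|E|\le E_0e^{-c'|t-t_0|/\sqrt\delta}$. Then
\begin{equation}\label{frame}
\Big\Vert\iint G_ke^{-ikc_0(t-t_0)}E\,dt_0\,dc_0\Big\Vert_{L^2_t}\lesssim E_0\norm{a_k}.
\end{equation}
To see this, cut $E$ off in $c_0$ and expand it in an absolutely convergent Fourier series in $c_0$. For each term, Cauchy--Schwarz in $t_0$ gives a factor $\delta^{1/4}$ and Plancherel in $c_0$ gives a factor $\delta^{1/2}$. Then use \eqref{stft}.

Let $\vartheta(c)$ be smooth, equal to $1$ for $|c|\le R-1$ and to $0$ for $|c|\ge R$. Define
\[
\varpi_1=-S\sqrt{\delta\gamma/\pi}\ \vartheta(c)\sum_k|k|\iint G_kHe^\Phi\,dt_0\,dc_0,\qquad\bw_1=\nabla^\perp\Delta_D^{-1}\varpi_1.
\]
On the support of $\vartheta'$ we have $|c-c_0|\ge T+4$. So \eqref{size} and Proposition \ref{app}(c) give
\begin{equation}\label{harm}
(\partial_t+\bu^\sharp\cdot\nabla-\nu\Delta)\varpi_1\quad\text{and}\quad1_J\,\bw_1\cdot\nabla\omega^\sharp\quad\text{are harmless,}
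\end{equation}
and $\norm{\Lambda\bw_1}\lesssim\delta^{-C}e^{(T+2)\gamma}$.

\medskip
\noindent\emph{Step 3) The induced flow.} The Green function of $\Delta_D^{-1}$ at frequency $l\ne0$ is
\[
-|l|^{-1}\sinh\big(|l|\min(y,y')\big)e^{-|l|\max(y,y')}.
\]
So for $y\notin J$ the field $\bw_1$ is determined by integrals of the form
\[
\mathcal I(h)=\sqrt{\gamma/\pi}\int\vartheta(c)h(c)e^{-ikc(t-t_0)-\gamma(t-t_0)-\gamma(c-c_*)^2}dc
\]
with $h$ holomorphic. The part $|c-c_0|\ge T+4$ is exponentially small. In the remaining part put $c=c_*+\zeta/\sqrt\gamma$, and move the path to $\im\zeta=-\operatorname{sgn}(k(t-t_0))$. The vertical sides are exponentially small too. Up to such errors,
\[
\mathcal I(h)=e^{-ikc_0(t-t_0)}E,\qquad E=\frac1{\sqrt\pi}\int h(c_*+\zeta/\sqrt\gamma)e^{-\zeta^2-ik\zeta(t-t_0)/\sqrt\gamma}d\zeta,
\]
where $|\re\zeta|\le(T+4)\sqrt\gamma$ on the path. The function $E$ is holomorphic in $c_0$, and
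\[
|E|\le C\sup|h|\,e^{-|k||t-t_0|/\sqrt\gamma}.
\]
For $h=1$ it equals $g_k(t-t_0)$ up to an exponentially small error. Note that $|k|/\sqrt\gamma\gtrsim\delta^{-1/2}$.

Below the support of $\varpi_1$, the mode $l=k+n$ of the stream function is a multiple of $\sinh(|l|y)$. It corresponds to
\[
h=\frac{|k|}{|l|}H_ne^{(|k|-|l|)y'},\qquad y'=3d+c/S.
\]
By \eqref{amp}, this differs from $1_{n=0}$ by $\lesssim|t-t_0|e^{-r|n|/5}$. The main term gives $\bw^0$ by \eqref{stft}. By \eqref{frame} with $E_0\lesssim\delta^{1/2}e^{-r|n|/5}$, the rest is smaller by a factor $\delta^{1/2}$. Thus
\begin{equation}\label{below}
\norm{1_{y\le9d/4}\Theta(\bw_1-\bw^0)}_\flat\lesssim1.
\end{equation}
For $y\ge15d/4$, the Green function and the weight $\Theta$ together give the factor $e^{-15d|l|/2}$. So we take
\[
h=\frac{|k|}{|l|}H_ne^{-15d|l|/2}\sinh(|l|y')e^{|k|y'}.
\]
This is $\lesssim e^{-r|n|/5}$, because $\re y'\le7d/2$ on the paths used. By \eqref{frame} and \eqref{below},
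\begin{equation}\label{outside}
\norm{1_{y\notin J}\Theta\bw_1}_\flat\lesssim\delta^{-1/2}.
\end{equation}

\medskip
\noindent\emph{Step 4) The reaction of the outer flow.} Let $P_{\ne}$ remove the mean in $x$. Let $\varpi_2=P_{\ne}\varpi_2$ and $\bw_2=\nabla^\perp\Delta_D^{-1}\varpi_2$ solve
\[
(\partial_t-\nu\Delta)\varpi_2+P_{\ne}\big(\bu^\sharp\cdot\nabla\varpi_2+(\bw_2+1_{y\notin J}\bw_1)\cdot\nabla\omega^\sharp\big)=0,
\]
with $\varpi_2=0$ on the wall and at $t=-s$. The Green function gives $\norm{\Theta\bw_2}_\flat\le C\norm{\Theta\varpi_2}$.

Perform the energy estimate for $\Theta\varpi_2$. The weight provides a damping of at least $\gamma$. Its commutator with the viscosity is bounded, since $\nu\mu^2\lesssim1$. The transport by $U_d$ is skew, and the rest of $\bu^\sharp$ is $O(\delta)$ and is absorbed by the viscosity. By \eqref{sharp} and \eqref{outside},
\[
\gamma\norm{\Theta\varpi_2}\lesssim\delta^{-1/2}\big(\norm{\Theta\varpi_2}+\delta^{-1/2}\big).
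\]
Hence $\norm{\Theta\varpi_2}\lesssim1$.

Take $\bw=\bw_1+\bw_2$. Then (ii) follows from \eqref{below}. Assertion (i) follows from Step 2 and from $5d\mu\le\gamma$. For (iii), let $f_1$ be the mean in $x$ of
\[
u_2^\sharp\varpi_2+w_2(\omega^\sharp-U_d'),
\]
where $u_2^\sharp$ and $w_2$ are the normal components of $\bu^\sharp$ and $\bw$. Then $\norm{\Lambda f_1}\lesssim1$ by \eqref{sharp}, \eqref{outside} and Proposition \ref{app}(c). The remainder $f_2$ consists of the terms in \eqref{harm} and the mean of the second one.
\end{proof}

\section{Estimate on the adjoint system}\label{secadj}

We first show that every Rayleigh mode is seen by the potential flows of Proposition \ref{wave}. For a profile $u=u(t,x,\cdot)$, $\alpha>0$ and $c\notin\mathbb R$, define on $L^2(\mathbb R_+)$
\[
\mathcal PX=(u-c)X-(\partial_z^2-\alpha^2)_D^{-1}(u_{zz}X),\qquad\mathcal OX=\int_0^\infty u_{zz}X\sinh(\alpha z)\,dz.
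\]
The operator $\mathcal P$ is a compact perturbation of an invertible one.

\begin{lemma}\label{ray}
Let $\eps$ be small, $\alpha|\im c|=\eps$, and $\mathcal PX=0$ with $X\ne0$. Then $\eps/\beta<\alpha\le C/\eps$, $|\re c|\le M_0$, and $\mathcal OX\ne0$.
\end{lemma}

\begin{proof}
The function $\Psi=(u-c)X$ solves Rayleigh's equation
\[
\Psi''-\alpha^2\Psi=\frac{u_{zz}\Psi}{u-c},\qquad\Psi(0)=0.
\]
Normalize it by $\int(|\Psi'|^2+\alpha^2|\Psi|^2)\,dz=1$. Then
\begin{equation}\label{rayid}
1\le\int\frac{|u_{zz}||\Psi|^2}{|u-c|}\,dz.
\end{equation}
This gives $\alpha\le C/\eps$. Howard's identity \cite{How} is $\int(u-c)^2(|X'|^2+\alpha^2|X|^2)\,dz=0$. Its imaginary part shows that $\re c$ is an average of $u$.

Suppose that $\alpha\le\eps/\beta$ along a sequence $\eps\to0$. Then $\alpha\to0$ and $|\im c|\ge\beta$. Since $|\Psi|^2\le z$, \eqref{rayid} bounds $c$. A subsequence converges locally uniformly to a solution of $(u-c)\Psi''=u_{zz}\Psi$ with $\Psi'\in L^2$, which is nonzero by \eqref{rayid}. The quantity $(u-c)\Psi'-u_z\Psi$ is constant and square integrable, so it vanishes. Thus $\Psi$ is a multiple of $u-c$. This contradicts $\Psi(0)=0$.

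Finally, if $\mathcal OX=0$, Green's formula becomes
\[
\Psi(z)=\alpha^{-1}\int_z^\infty\sinh\big(\alpha(z'-z)\big)\frac{u_{zz}\Psi}{u-c}(z')\,dz'.
\]
Since $u_{zz}$ decays faster than every exponential, $\Psi$ vanishes for large $z$, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obs}]
Suppose the estimate fails along a sequence $\delta\to0$. Write $\varphi=\nabla^\perp\xi$ with $\xi|_{y=0}=0$, and put
\[
g=\mathbb PL^*\varphi,\qquad\phi=\Lambda^{-1}\varphi,\qquad\Gamma=\gamma+A\varrho(t)\mu_1(D).
\]
Normalize by $\delta\norm{\Gamma^{1/2}\phi}^2=1$. Then
\begin{equation}\label{contra}
\norm\phi\le\eps^{-1/2},\qquad\norm{\Lambda^{-1}g}\lesssim e^{-(T+4)\gamma}.
\end{equation}

\medskip
\noindent\emph{Step 1) Energy estimate.} Conjugation by $\Lambda^{-1}$ turns $-\partial_t$ into $-\partial_t+\Gamma$. The symmetric part of the conjugated transport $(u+B(y/d))\partial_x$ is bounded, as a quadratic form, by
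\begin{equation}\label{comm}
C+C\varrho(t)\big(\mu_1(D)+\eps^{-3}/\delta\big)\le\Gamma/4.
\end{equation}
This holds once $A$ is large and $\eps$ is small, and it fixes $A$. The rest of $\tilde\bu$ is $O(\delta)$. The only entry of $\nabla\tilde\bu$ which is not bounded is $\delta^{-1}u_z+O(1)$. So the energy estimate gives
\[
\norm{\Gamma^{1/2}\phi}^2+\nu\norm{\nabla\phi}^2\le C\delta^{-1}\norm\phi\norm{\comi z^{-2}\phi_2}+o(\delta^{-1}).
\]
Hence
\begin{equation}\label{lower}
\norm{\comi z^{-2}\phi_2}\ge\eps^{1/2}/C,\qquad\norm{\nabla\phi}\lesssim\delta^{-3/2}.
\end{equation}
We shall contradict the first inequality.

Apply \eqref{stokes} backward in time. It gives $\nu\norm{\nabla^2\phi}\lesssim\delta^{-3/2}$. If $\Pi$ is a cutoff to $|k|\lesssim1/\delta$, write the horizontal transport in divergence form to get $\nu\norm{\nabla^2\Pi\phi}\lesssim\delta^{-1}$. With \eqref{lower}, the trace inequality yields
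\begin{equation}\label{trace}
\nu\norm{\partial_y\phi|_{y=0}}\lesssim\delta^{-1/2},\qquad\nu\norm{\partial_y\Pi\phi|_{y=0}}\lesssim\delta^{-1/4}.
\end{equation}

\medskip
\noindent\emph{Step 2) The equation for the normal velocity.} Taking the curl of $L^*\varphi$ gives
\[
\Delta(-\partial_t\xi-\tilde\bu\cdot\nabla\xi-\nu\Delta\xi)=\curl g+\varphi\cdot\nabla\tilde\omega.
\]
The expression in parentheses equals $-\nu\partial_y\varphi_1$ on the wall. So, on nonzero modes,
\begin{equation}\label{xi}
-\partial_t\xi-\tilde\bu\cdot\nabla\xi-\nu\Delta\xi=\Delta_D^{-1}(\curl g+\varphi\cdot\nabla\tilde\omega)-\nu e^{-|D|y}(\partial_y\varphi_1|_{y=0}).
\end{equation}
Put $Y=-\delta^{1/2}\phi_2$, regarded as a function of $(t,x,z)$. Its norm in $L^2(dt\,dx\,dz)$ is $\norm{\phi_2}$. Let $\Pi=\Pi(\delta D)$ be a smooth cutoff with compact support away from $0$. Apply $\delta^{3/2}\partial_x\Pi\Lambda^{-1}$ to \eqref{xi}. We obtain, in $L^2(dt\,dx\,dz)$,
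\begin{equation}\label{Y}
\big(-\delta\partial_t+\delta\Gamma-(u+B)^\Lambda\delta\partial_x\big)\Pi Y+\delta\partial_x(\partial_z^2+\delta^2\partial_x^2)_D^{-1}\Pi(u_{zz}^\Lambda Y)=o(1),
\end{equation}
where $f^\Lambda=\Lambda^{-1}f\Lambda$. Indeed, the viscous term is $O(\delta^{1/2})$ by \eqref{lower}, and the harmonic term is $O(\delta^{1/4})$ by \eqref{trace}. The following terms are $O(\delta)$: the commutators with $\Pi$, the $O(\delta)$ part of $\tilde\bu$, the term $\delta^{-1}\varphi_1u_{xz}$, and $\operatorname{div}(\varphi(\tilde\omega-\delta^{-1}u_z))$.

\medskip
\noindent\emph{Step 3) Low and high frequencies.} Put $\alpha=\delta|k|$. For $\alpha\le\eps^2$, incompressibility gives $|\phi_{2,k}|\le\eps^2\int_0^z|\phi_{1,k}|\,d\tilde z$. So these frequencies contribute at most $C\eps^{3/2}$ to $\norm{\comi z^{-2}\phi_2}$.

Choose $\alpha_2$, independent of $\delta$, such that $\delta\Gamma\ge\eps^{-3}$ for $\alpha\ge\alpha_2$. By the normalization, these frequencies contribute at most $\eps^{3/2}$.

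For $\eps^{-3}\le\alpha\le\alpha_2$, take $\Pi=1$ on this range, with support in $\alpha\ge\eps^{-3}/2$. The last term on the left of \eqref{Y} has norm at most $C\eps^3\norm Y$. Pair \eqref{Y} with $\Pi Y$ and use \eqref{comm}. This gives
\[
\eps\norm{\Pi Y}^2\le C\eps^3\norm Y\norm{\Pi Y}+o(1).
\]
So the contribution is again at most $C\eps^{3/2}+o(1)$.

For small $\eps$, these three contributions are much smaller than the lower bound in \eqref{lower}. It remains to show that the contribution of $\eps^2\le\alpha\le\eps^{-3}$ tends to zero.

\medskip
\noindent\emph{Step 4) The observation.} Let $a$ and $\bw$ be as in Proposition \ref{wave}. The field $\bw$ is divergence free and tangent to the wall, and $\varphi$ vanishes near both ends of $I_1$. Hence
\[
\Big|\int\xi\,\curl L\bw\Big|\le\Big|\int g\cdot\bw\Big|+\nu\Big|\int_{y=0}\partial_y\varphi_1\,w_1\Big|.
\]
The first term on the right tends to zero by \eqref{contra} and (i). The second is $\lesssim\delta^{-3/4}$ by (ii) and \eqref{trace}. Here we use the second bound in \eqref{trace} for $\bw^0$, and the first for $\bw'$.

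Now insert (iii) on the left. On the support of $\bu^\ell$ we have $e^{\mu y}\le e^{2\eps^{-3}z}$, and this factor is absorbed by the decay of $\bu^\ell$ and $\omega^\ell$. After integration by parts, the terms containing $\varpi_2$, $f_1$ and $f_2$ are $\lesssim1$, and
\[
\Big|\int\xi\,\bw'\cdot\nabla\omega^\ell\Big|=\Big|\int\omega^\ell\,\bw'\cdot\nabla\xi\Big|\lesssim\delta^{-1/2}.
\]
Therefore $\int\xi\,\bw^0\cdot\nabla\omega^\ell=o(\delta^{-1})$. The leading part of $\bw^0\cdot\nabla\omega^\ell$ is $\delta^{-2}w_2^0u_{zz}$. Pass to the variable $z$ and integrate by parts in $x$. Since $|\Lambda^{-1}\xi|\le\int_0^y|\phi_1|\,d\tilde y$, the other terms are $O(1)$. We arrive at
\[
\int Y\,u_{zz}\sinh(\delta|D|z)a\ dt\,dx\,dz=o(1),
\]
uniformly in $a$. We have replaced $e^{\gamma t}\xi$ by $\Lambda^{-1}\xi$ here. They agree for $\alpha\le2\eps^{-3}$, and the analyticity of $u$ makes the coupling with higher frequencies exponentially small. By duality,
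\begin{equation}\label{out}
\Big\Vert\Pi_{\mathcal B}\int_0^\infty\sinh(\delta|D|z)(u_{zz}Y)\,dz\Big\Vert=o(1)
\end{equation}
for every smooth cutoff $\Pi_{\mathcal B}(\delta\tau,\delta k)$ supported in $\mathcal B$. We choose it equal to $1$ where $\eps/\beta\le\alpha\le C/\eps$ and $|\tau|\le M_0|k|$, with $C$ from Lemma \ref{ray}.

\medskip
\noindent\emph{Step 5) The middle frequencies.} Take $\Pi=1$ on $\eps^2\le\alpha\le\eps^{-3}$, with support in $\eps^2/2\le\alpha\le\frac32\eps^{-3}$. Then $\delta\Gamma=\eps$ in \eqref{Y}, and the conjugations by $\Lambda$ can be dropped with an exponentially small error.

Put $\tilde Y=1_{z<d/\delta}\Pi Y$. We have $B=0$ on its support. The function $u_{zz}$ decays rapidly, and the Green function decays like $e^{-\alpha|z-z'|}$. So $\tilde Y$ satisfies \eqref{Y} without $B$, and it satisfies \eqref{out}.

These two relations form a semiclassical system in $(t,x)$ with parameter $\delta$. Its operator valued principal symbol is
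\[
\mathsf p=\big(-i\delta k\,\mathcal P,\ \Pi_{\mathcal B}\,\mathcal O\big),\qquad c=-\frac{\tau+i\gamma}k,\qquad\alpha|\im c|=\eps.
\]
By Lemma \ref{ray}, $\mathsf p$ is injective. Its range is closed, because $\mathcal P$ is Fredholm. For large $\delta|\tau|$ it is clearly elliptic. By compactness,
\[
\norm{\mathsf pX}\ge c'\comi{\delta\tau}\norm X
\]
for $(t,x)\in I\times\mathbb T$, all $\tau$, and $\eps^2/4\le\alpha\le2\eps^{-3}$, with $c'>0$ independent of $\delta$.

Thus $(\mathsf p^*\mathsf p)^{-1}\mathsf p^*$ is a smooth left inverse on this region. We quantize it and use $L^2$ boundedness together with the composition rule $\operatorname{Op}(\mathsf q)\operatorname{Op}(\mathsf p)=\operatorname{Op}(\mathsf q\mathsf p)+O(\delta)$. See \cite[Chapter 4]{Zw}; the proofs are the same for symbols acting between Hilbert spaces. It follows that $\norm{\tilde Y}=o(1)$.

Since $\comi z^{-2}\to0$ uniformly on $z\ge d/\delta$, we get $\norm{\comi z^{-2}\Pi\phi_2}=o(1)$. Together with Step 3, this contradicts \eqref{lower}.
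\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{reg}]
Fix $\eps\le\eps_0$ with $\eps^5\le r$ and $(2T+6)\eps\le c_1/4$. This is possible because $c_1$ does not depend on $d$. Let $d\le\eps^5$.

Suppose $\Lambda f\in L^2$. By Theorem \ref{obs}, the functional
\[
\Lambda^{-1}\mathbb PL^*\varphi\mapsto\int f\cdot\varphi
\]
is well defined and bounded. The Riesz theorem gives a field $\bw=\mathbb P\bw$, depending linearly on $f$, such that
\[
\int\bw\cdot L^*\varphi=\int f\cdot\varphi\ \text{ for all test fields},\qquad\norm{\Lambda\bw}\le e^{(T+4)\gamma}\norm{\Lambda f}.
\]
So $\bw$ is a very weak solution of $L\bw+\nabla q=f$ on $I_1$ with the no-slip condition. Its initial value is not prescribed.

The field $\Lambda\bw$ solves the Stokes system with a right side in $L^2_tH^{-1}$. Multiply it by a cutoff in time, and use uniqueness of very weak solutions, the energy estimate, and then \eqref{stokes}. This shows that $\bw$ is a strong solution for $t\ge-s/2$, with a loss of powers of $\delta$ only.

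Let $\norm\bw_{**}$ be the norm of $e^{\varrho(t)|D|}\bw$ in $L^\infty_tH^1\cap L^2_tH^2$ on $[-s/2,T+s]$. By \eqref{weight}, the operator $\mathcal S:f\mapsto\bw$ satisfies
\[
\norm{\mathcal Sf}_{**}\le e^{(2T+6)\gamma}\norm{e^{\varrho|D|}f}\le e^{c_1/4\delta}\norm{e^{\varrho|D|}f}.
\]
We also have $\norm{e^{\varrho|D|}(\bw\cdot\nabla\bw')}\le C\norm\bw_{**}\norm{\bw'}_{**}$ on that interval.

Let $\eta(t)$ be smooth, vanishing for $t\le-s/2$ and equal to $1$ for $t\ge-s/4$. By Proposition \ref{app}(a), the map
\[
\bw\mapsto-\mathcal S\big(\eta(\bR+\bw\cdot\nabla\bw)\big)
\]
is a contraction of the ball $\norm\bw_{**}\le e^{-c_1/2\delta}$. For its fixed point, $\bu^\nu=\tilde\bu+\bw$ solves \eqref{ns} exactly for $-s/4\le t\le T+s$. This solution is smooth for $t\ge0$, and it extends to all later times by two dimensional regularity.

The field $\bw$ is exponentially small in $L^2$, and also in $L^\infty$ because of the analytic weight. The error bound now follows from the definition of $\bu_0$ and Proposition \ref{app}(b).
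\end{proof}

To pass to Gevrey solutions we approximate them by regular ones on the same time interval. The proof uses a weight in $z$ in place of the auxiliary functions of \cite{DG,LMY}.

\begin{proposition}\label{gev}
Under the assumptions of Theorem \ref{main}, $u$ is the uniform limit of solutions of \eqref{pr} on $[0,T]$ which are regular on compact subintervals of $(0,T]$.
\end{proposition}

\begin{proof}
In this proof $C$ depends only on $\rho$, $\sigma$ and the bound for $\norm u_{\rho,\sigma}$, and norms are taken at fixed time. Let $P_n$ be the projection on $|k|\le n$, and put
\[
\bar u=U+\chi(z/Z)P_n(u-U),\qquad\varrho_n=\rho n^{1/\sigma-1}/4.
\]
Let $\bar v$ be the normal velocity of $\bar u$, and $\bar f$ its residual in \eqref{pr}. Then $\bar f$ vanishes at $z=0$ and has frequencies at most $2n$. For $Z=Z(n)$ large, the Gevrey bound gives
\[
\norm{\comi z^2\comi De^{\varrho_n\comi D}\partial_z\bar f}\le Ce^{-\rho n^{1/\sigma}/3}.
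\]
Since $\varrho_n|k|\le\rho|k|^{1/\sigma}/4$ for $|k|\le n$, the coefficients formed from $\bar u$ are bounded in analytic norms of radius $2\varrho_n$, uniformly in $n$.

We seek a solution $\bar u+w$ with $w|_{t=0}=0$, where $w$ vanishes at $z=0$ and at infinity. Put $g=\partial_zw$ and $\psi=\int_0^zw\,d\tilde z$. Then $\partial_zg|_{z=0}=0$, $\int_0^\infty g\,dz=0$, and
\[
(\partial_t+\bar u\partial_x+\bar v\partial_z-\partial_z^2)g+w\bar u_{xz}-\psi_x\bar u_{zz}=-\partial_z\bar f-wg_x+\psi_xg_z.
\]
The term that loses a derivative is $\psi_x\bar u_{zz}$. Let $K\ge1$ and $W=\comi z^2e^{-K\min(z,\sqrt K)}$. Young's inequality gives
\[
\norm{e^{-Kz}\psi_k}_{L^2(0,\sqrt K)}\le K^{-2}\norm{Wg_k}.
\]
The formula $\psi=-\int_0^\infty\min(z,z')g(z')\,dz'$ gives
\[
|\psi_k|+|w_k|\le Ce^{K^{3/2}}\norm{Wg_k}.
\]
On $z\ge\sqrt K$, the weight $\comi z^6$ in the norm of $\bar u_{zz}$ supplies a factor $K^{-2}$. Therefore multiplication by $\bar u_{zz}$ maps $\psi$ to $L^2(W^2dz)$ with the bound $CK^{-2}\norm{Wg}$. In the same way, $w\bar u_{xz}$ is bounded by $C\norm{Wg}$.

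Put $G=\comi De^{\tilde\varrho(t)\comi D}g$ with $\tilde\varrho\le\varrho_n$. Estimate the transport as in Section \ref{secapp}, and the quadratic terms by the product rule in $x$. We obtain
\begin{multline*}
\frac d{dt}\norm{WG}^2+\norm{W\partial_zG}^2\\
\le2\big(\tilde\varrho'+C(\tilde\varrho+K^{-2}+\mathcal N)\big)\norm{W\comi D^{1/2}G}^2+CK^2\norm{WG}^2+Ce^{-2\rho n^{1/\sigma}/3},
\end{multline*}
where $\mathcal N=e^{K^{3/2}}(\norm{WG}+\norm{W\partial_zG})$.

As in Chemin's method \cite{Ch}, let the radius adapt to the solution:
\[
\tilde\varrho'=-C(\tilde\varrho+K^{-2}+\mathcal N),\qquad\tilde\varrho(0)=\varrho_n.
\]
Take $K^2=b/\varrho_n$ with $b=\max(\rho,4CTe^{CT})$. As long as $\tilde\varrho>0$, Gronwall's inequality gives
\[
\norm{WG(t)}^2+\int_0^t\norm{W\partial_zG}^2dt'\le C_T\exp\Big(\frac{4CbT}\rho\,n^{1-1/\sigma}-\frac{2\rho}3\,n^{1/\sigma}\Big).
\]
For large $n$ the right side is at most $C_Te^{-\rho n^{1/\sigma}/2}$. This is true for every $T$ if $\sigma<2$, and for $T\le T_*$ if $\sigma=2$.

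Since $K^{3/2}=o(n^{1/\sigma})$, we get $\int\mathcal N\,dt=o(\varrho_n)$. Hence $\tilde\varrho\ge\varrho_ne^{-CT}/2$, and the estimate closes on $[0,T]$. It applies equally to the Galerkin approximations in $x$ of the equation for $w$, which gives existence. It also shows that $\bar u+w\to u$ uniformly as $n\to\infty$.

It remains to check that $\bar u+w$ is regular. For $t>0$ it is smooth by parabolic regularity in $z$, with tangential derivatives controlled by a slight decrease of the radius. Its derivative in $z$ solves a transport--diffusion equation with bounded divergence free drift and compactly supported data. So this derivative lies in $L^2(e^{2Mz}dx\,dz)$ for every $M$. Interpolation with the analytic bounds gives the required decay of all derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $u$ is bounded and Lipschitz in time. By Proposition \ref{gev} and small translations in time, there are numbers $T_j\uparrow T$ and solutions $u_j$, regular near $[0,T_j]$, with $|u_j-u|\le1/j$ on $[0,T_j]$.

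Apply Theorem \ref{reg} to $u_j$ with $M_0=\sup|u|+1$ and some $d_j\le1/j$. The same function $B$ serves for all $j$. Choose $\nu_j\downarrow0$ such that, for $\nu\le\nu_j$, the solution of Theorem \ref{reg} exists and each of the following is at most $1/j$:
\begin{itemize}
\item the error in Theorem \ref{reg};
\item the ratio $\sqrt\nu/d_j$;
\item the supremum over $[0,T_j]$ of $\norm{u_j(t,x,y/\sqrt\nu)-U}_{L^2(\mathbb H)}$.
\end{itemize}
For $\nu_{j+1}<\nu\le\nu_j$, take that solution and put $h_\nu=d_j$. Since $\norm{B(y/h_\nu)}_{L^2(\mathbb H)}\le Ch_\nu^{1/2}$, both limits in Theorem \ref{main} follow.
\end{proof}

\end{document}
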